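\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{MR}{Main Result}

\title{Continuity of curvature measures with respect to the Gromov--Hausdorff topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
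\maketitle

\begin{abstract}
We show that the curvature measures of closed Riemannian manifolds with sectional curvature bounded below converge along every non-collapsing Gromov--Hausdorff convergent sequence, and that the limit depends only on the limit space. This proves a conjecture of Alesker and Petrunin in all dimensions and degrees, with no restriction on the singularities of the limit. No mass bound is assumed: we bound all exterior powers of the curvature tensor in $L^1$ in terms of dimension, diameter and volume. We embed the manifolds by distance functions and show that the images are zero sets of differences of convex functions, with uniform bounds. The curvature estimate then follows from a Monge--Amp\`ere equation, and convergence from the continuity of the normal cycle.
\end{abstract}

\section{Introduction}

Weyl \cite{Weyl} found in 1939 that the coefficients in the tube formula of a closed submanifold of Euclidean space depend only on its metric. These coefficients, the \emph{intrinsic volumes}, are the total masses of the \emph{curvature measures}, which Federer \cite{Federer} extended to sets with positive reach. Curvature measures were later recovered from a single current, the \emph{normal cycle} \cite{Zahle}, which exists for singular sets as different as subanalytic sets \cite{Fu} and WDC sets \cite{PR}. Since curvature involves two derivatives, a basic problem is to find weak notions of convergence under which these objects are continuous. Cohen-Steiner and Commaret \cite{CSC} recently showed that $C^0$ convergence is enough, provided the normal cycles have bounded mass.

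The problem has an intrinsic form, in which a lower curvature bound replaces both the ambient space and the mass bound. Alesker, in a joint project with Petrunin, conjectured that all intrinsic volumes converge along a non-collapsing Gromov--Hausdorff convergent sequence of closed manifolds with sectional curvature bounded below, and that the limit depends only on the limit space \cite[Conjecture 3.3]{Alesker}. Three cases are in the literature. The volume converges by \cite{BGP}, and the Euler characteristic by Perelman's stability theorem \cite{Kap}. The total scalar curvature was bounded by Petrunin \cite{PetScal}, and shown to converge by Lebedeva and Petrunin \cite{LP}; see \cite{Li, GLL} for recent work on this integral. The remaining intrinsic volumes are nonlinear in the curvature tensor. From degree three on, their integrands have no sign even when the sectional curvature is positive \cite{Geroch}. We prove the conjecture, in a form that also localizes.

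\begin{definition}[Curvature measures]
Let $(M,g)$ be a closed Riemannian $n$-manifold with curvature tensor $R$. For $0\le 2k\le n$, its curvature measure of order $n-2k$ is
\[
\Lambda_{n-2k}(M,\cdot)=\frac{[R^kg^{n-2k}]}{(2\pi)^k\,k!\,(n-2k)!}\,dV,
\]
where $R^k$ is the $k$-th exterior power of $R$ and the bracket is the contraction recalled in Section~\ref{sec:forms}. Its total mass is the intrinsic volume $V_{n-2k}(M)$. The other intrinsic volumes of $M$ vanish.
\end{definition}

For $n\ge2$, let $\mathcal M(n,D,v)$ be the class of closed connected $n$-manifolds with sectional curvature at least $-1$, diameter at most $D$ and volume at least $v>0$.

\begin{MR}
Let $0\le 2k\le n$.
\begin{enumerate}
\item Every $M\in\mathcal M(n,D,v)$ satisfies $\int_M|R^k|\,dV\le C(n,D,v)$.
\item If $M_i\in\mathcal M(n,D,v)$ converge to an Alexandrov space $X$ in the Gromov--Hausdorff sense, then the measures $\Lambda_{n-2k}(M_i,\cdot)$ converge weakly to a finite signed measure on $X$ that depends only on $X$.
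\end{enumerate}
\end{MR}

Thus every compact smoothable Alexandrov space has curvature measures of all orders, and they are the usual ones when the space is a smooth manifold. The first statement also gives the bound on intrinsic volumes predicted by \cite[Conjecture 3.1]{Alesker}, but with a constant that depends on $v$. We do not treat collapsing sequences, so that conjecture is not settled here.

The proof transfers the problem to Euclidean space. We embed $M$ by distance functions and show that one Lipschitz convex function on the ambient space governs the geometry of $M$ at all locations and scales (Section~\ref{sec:scales}). This allows us to cover $M$ by boundedly many maps whose components are differences of convex functions (Section~\ref{sec:param}). In these coordinates the curvature estimate becomes linear (Section~\ref{sec:mass}). The theorem of \cite{CSC} then gives convergence for all metrics induced from the ambient space, and analytic continuation carries it to the original metrics (Section~\ref{sec:conv}).

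Several ideas come from elsewhere. Making distance functions concave by a quadratic correction, and building charts from $n+1$ concave functions, are due to Perelman \cite{PerMorse, PerDC}. The convex function comes from the remainder in Pr\'ekopa's theorem, computed with Reilly's formula as in \cite{KM}. The Monge--Amp\`ere equation is used as in Serre's compensated integrability \cite{Serre}. The final induction follows the pattern of Bedford and Taylor \cite{BT}.

\section{Double forms and normal cycles}\label{sec:forms}

A double form of degree $p$ on an $n$-dimensional Euclidean space is an element of $\Lambda^p\otimes\Lambda^p$. Taking wedge products in both factors makes these forms a commutative algebra. Symmetric bilinear forms have degree $1$. Curvature tensors have degree $2$, normalized so that the unit sphere has $R=g^2/2$. For $\omega$ of degree $n$, we write $[\omega]$ for its value on two copies of an orthonormal basis. For symmetric forms, $|B|\le P$ means $-P\le B\le P$.

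\begin{lemma}[Pointwise bound]\label{lem:pointwise}
Let $\mathcal R$ be a curvature tensor with nonnegative sectional curvature, let $|B_l|\le P$, and let $S$ be positive definite. Then
\[
|[\mathcal R^jB_1\cdots B_{n-2j}]|\le C_n(\det S)^{1+j-n}\,[\mathcal RS^{n-2}]^j\,[PS^{n-1}]^{n-2j}.
\]
\end{lemma}

\begin{proof}
Both sides transform in the same way under a change of basis, so we may take $S=g$. Then the scalar curvature bounds the norm of $\mathcal R$, and the trace of $P$ bounds the norm of $B_l$.
\end{proof}

\begin{lemma}[Changing the metric]\label{lem:metric}
Let $\gamma=tg+\sum s_{ab}\,du_a\,du_b$ be a Riemannian metric, where $t$ and $s_{ab}=s_{ba}$ are constants. Put $G_{ab}=\gamma^{-1}(du_a,du_b)$. Then
\begin{align*}
R_\gamma&=tR+\tfrac12\textstyle\sum(s-sGs)_{ab}\,\nabla^2u_a\,\nabla^2u_b,\\
\nabla^2_\gamma\phi&=\nabla^2\phi-\textstyle\sum s_{ab}\,\gamma^{-1}(d\phi,du_b)\,\nabla^2u_a .
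\end{align*}
For any metric $\gamma$, the derivative of $\int\phi\,[R_\gamma^k\gamma^{n-2k}]_\gamma\,dV_\gamma$ in the direction of a symmetric tensor $B$ is
\begin{equation}\label{eq:variation}
\frac{n-2k}{2}\int\phi\,[R_\gamma^k\gamma^{n-2k-1}B]_\gamma\,dV_\gamma-\frac k2\int[R_\gamma^{k-1}\gamma^{n-2k}\,\nabla_\gamma^2\phi\;B]_\gamma\,dV_\gamma .
\end{equation}
\end{lemma}

\begin{proof}
For $t>0$ and $s$ positive definite, the first two formulas are those of Gauss for the graph of $u$. They extend by analyticity. For $\phi=1$, \eqref{eq:variation} is the variation formula for Gauss--Bonnet curvatures \cite{Labbi}. In general, the only derivatives of $B$ come from the variation of $R$, which is $-\frac12$ times the covariant exterior derivative of $B$ in both factors, up to algebraic terms. By the second Bianchi identity, two integrations by parts move these derivatives onto $\phi$.
\end{proof}

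For a closed submanifold $Z\subset\R^d$, the normal cycle $N_Z$ is the current of integration over the unit normal bundle. The integral of a smooth function of $\R^d$ against $\Lambda_{n-2k}(Z,\cdot)$ is the value of $N_Z$ on a smooth form that does not depend on $Z$ \cite{Weyl, Zahle}. We use the following case of the main theorem of \cite{CSC}, in the version given there for sets of positive reach.

\begin{theorem}[Continuity of normal cycles \cite{CSC}]\label{th:CSC}
Let $Z_i\subset\R^d$ be closed submanifolds whose normal cycles have bounded mass. Suppose there are homeomorphisms $Z_i\to Z\subset\R^d$ whose displacements tend uniformly to $0$. Then $Z$ admits a normal cycle, and $N_{Z_i}$ converges to it in the flat norm.
\end{theorem}

\section{D.c.\ functions and distance embeddings}

Until the end of Section~\ref{sec:mass}, $M$ belongs to $\mathcal M(n,D,v)$ and $\tau>0$ is an auxiliary resolution that will tend to $0$. A bound is \emph{uniform} if it depends neither on $M$ nor on $\tau$. The letters $c,C$ denote uniform positive constants, which may depend on constants fixed before them. By Bishop--Gromov, $ct^n\le\Vol B(x,t)\le Ct^n$ for bounded $t$.

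We use Greene--Wu smoothing \cite{GW}. A Lipschitz function with $\nabla^2f\le B$ in the support sense, where $B$ is continuous, is a uniform limit of smooth functions satisfying the same inequality up to an error that tends to $0$. Their gradients approach the convex hull of the nearby supergradients of $f$.

\begin{definition}[Controls, d.c.\ functions and ratios]
Let $\PP$ be a convex set of uniformly bounded size in a Euclidean space. A \emph{control} is a convex function on $\PP$ with a uniform Lipschitz constant. A function is \emph{d.c.} if it is uniformly bounded and is a difference of two controls. Given a positive d.c.\ function $t$, a \emph{ratio} is a uniformly bounded function $\omega$ such that $t\omega$ is d.c. A function on an open subset of $\PP$ is \emph{almost concave} if it is locally Lipschitz with a uniform constant and becomes locally concave after one control is subtracted.
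\end{definition}

D.c.\ functions are stable under sums, maxima, minima and composition \cite{Hartman}. A function of ratios with uniform $C^2$ bounds is a ratio, because $t\varphi(u/t)+C|(t,u)|$ is convex on a cone $|u|\le C't$. Mollification makes a d.c.\ function smooth while changing it by less than $\tau$.

The letter $\Theta$ denotes a smooth control that may change from line to line, and $\Theta''$ is its Hessian. A smooth d.c.\ function satisfies $|u''|\le\Theta''$. If $t$ and a ratio $\omega$ are smooth, then differentiating $|(t,t\omega)|$ twice gives $t|d\omega|^2\le\Theta''$.

\begin{lemma}[Extension]\label{lem:extension}
Let $b$, $\bar u$ and $t>0$ be d.c. Let $u$ be almost concave on $\{b<2t\}$, with $|u-\bar u|\le C_0t$ there. Then some d.c.\ function equals $u$ on $\{b\le t\}$.
\end{lemma}

\begin{proof}
The function $\min\{u+4C_0(b-t)_+,\ \bar u+C_0t\}$ is almost concave and equals its second entry where $b\ge 3t/2$. Extend it by that entry.
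\end{proof}

\begin{lemma}[Thresholds]\label{lem:threshold}
Let $u$ be d.c.\ on $\PP\times[0,s_0]$ and let $\eps>0$. There is a d.c.\ function $\sigma\ge0$ on $\PP$ such that $u(p,s)\le2\eps s$ whenever $s\ge\sigma(p)$, and $\sigma(p)=0$ if $u(p,s)\le\eps s$ for all $s$.
\end{lemma}

\begin{proof}
Write $u=u_1-u_2$ with $u_1,u_2$ concave. For $\kappa$ in a bounded grid of step $\eps/2$, put
\[
\sigma_\kappa(p)=\max_s\,(u_1-(\kappa+\eps)s)-\max_s\,(u_2-\kappa s).
\]
This is a difference of concave functions, and $\sigma_\kappa\le\max_s(u-\eps s)$. Given $(p,s)$, choose $\kappa$ just above a slope of $u_2(p,\cdot)$ at $s$. The second maximum is then at most $u_2(p,s)-\kappa s+\eps s/2$, so $\sigma_\kappa(p)\ge u(p,s)-3\eps s/2$. Take $\sigma=\frac2\eps\max_\kappa(\sigma_\kappa)_+$.
\end{proof}

Non-collapsed spaces are known to admit bi-Lipschitz embeddings; see \cite{EB}, where the result is credited to Alexander, Kapovitch and Petrunin. We need a smooth semiconcave one.

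\begin{proposition}[Distance embedding]\label{prop:embedding}
There is a uniform $\varsigma>0$ with the following property. Let $o_1,\dots,o_N$ be $\varsigma$-separated and $4\varsigma$-dense in $M$, and let $h_a$ be a sufficiently fine smoothing of $d(o_a,\cdot)^2$. Then $h:M\to\R^N$ is uniformly bi-Lipschitz, and $\nabla^2h_a\le Cg$.
\end{proposition}

\begin{proof}
For small $\varsigma$, at least $c\varsigma^{-n}$ of the points $o_a$ lie at distance at least $c$ from any given point. Let $d(x,y)\le s\le D$, $s'=s/10D$ and $\varsigma\le\vartheta\le1$. Call $a$ \emph{split} if $|d(x,o_a)-d(y,o_a)|\le c_1\varsigma^2s$ and there are shortest geodesics $\beta,\beta':[0,1]\to M$ from $x$ and $y$ to $o_a$ with $d(\beta(s'),\beta'(s'))\ge\vartheta s$. We claim that, for small $c_1$, at most $C\varsigma^{1-n}/\vartheta$ indices are split.

The function $F=\frac12\min\{d(x,\cdot),d(y,\cdot)\}^2$ satisfies $\nabla^2F\le(1+CF)g$. Let $\Psi$ be the time $\log(1/s')$ gradient flow of a fine smoothing of $F$. It is a diffeomorphism, and it is $C/s$-Lipschitz on $B(x,10s)$. The curve $\beta(s'e^r)$ is a gradient curve of $\frac12d(x,\cdot)^2\ge F$, and along it these two functions differ by at most $Cc_1\varsigma^2s^2e^r$. By semiconcavity, its distance $\ell$ to the flow line with the same starting point satisfies
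\[
\ell\ell'\le(1+Cs^2e^{2r})\,\ell^2+Cc_1\varsigma^2s^2e^r .
\]
Hence $\Psi(\beta(s'))\in B(o_a,\varsigma/8)$ for small $c_1$, and likewise for $\beta'$. So $\beta(s')$ and $\beta'(s')$ are joined by a curve in $\Psi^{-1}B(o_a,\varsigma/4)$. Inside $B(x,3s)$, the curves of different indices are $c\varsigma s$ apart, and each contains $c\vartheta/\varsigma$ points that are $c\varsigma s$-separated. This ball contains at most $C\varsigma^{-n}$ such points, which proves the claim.

With $s=d(x,y)$ and $\vartheta=1/2$, the claim shows that the unsmoothed map is uniformly bi-Lipschitz. With $x=y$ and $s\to0$, it shows that all but $C\varsigma^{1-n}/\vartheta$ of the functions $d(o_a,\cdot)^2$ have a superdifferential of diameter at most $\vartheta$ at $x$. The vectors $\log_xo_a$ are $c\varsigma$-separated, so at most $C\vartheta\varsigma^{-n}$ of them lie within $2\vartheta$ of a given hyperplane. Choose $\vartheta$ small, and then $\varsigma$. For each unit vector $w$ at $x$, all supergradients of one of the functions then have product with $w$ of the same sign and of size at least $\vartheta$. By upper semicontinuity and compactness, fine smoothings are bi-Lipschitz on close pairs. On the other pairs this follows from uniform convergence.
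\end{proof}

Fix such an $h$. Put $Y=h(M)$ and $h_0=\sum_ah_a$, and let $\B$ be a ball of uniform radius containing the unit neighborhood of $Y$. For large $C$, the form $A=Cg-\nabla^2h_0$ satisfies
\[
A\ge g,\qquad |\nabla^2h_a|\le A .
\]

\section{Controlled scales}\label{sec:scales}

This section shows that one convex function governs all balls of $M$. A pair $(z,t)$ with $z\in\B$ and $t>0$ defines rescaled coordinates $q=(h-z)/t$ on $M$. When $(z,t)$ moves with velocity $(\dot z,\dot t)$ and a point moves with velocity $w$, we put
\[
\nu=\dot t/t,\qquad \dot q(w)=(dh(w)-\dot z)/t-\nu q .
\]
The next quantity measures how far the motion of the ball $\{|q|\le L\}$ is from a similarity.

\begin{definition}[Controlled scales]
For a smooth vector field $V$ on $\{|q|\le L\}$, let
\begin{gather*}
e(V)=t|\nabla V-\nu\id|^2+t|\dot q(V)|^2+A(V,V)+t|\Ric(V,V)|,\\
\mathcal E_L=\inf_V\ t^{-n}\int_{|q|\le L}e(V).
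\end{gather*}
A d.c.\ function $\delta\ge\max\{\tau,\dist(\cdot,Y)\}$ on $\B$ is a \emph{controlled scale} if for every $L$ there is a control $\Theta(z,t)$ with $\mathcal E_L\le\Theta''(\dot z,\dot t)$ whenever $\delta(z)/L\le t\le L$.
\end{definition}

Taking $V=0$ shows that a large constant is a controlled scale. The minimum of two controlled scales is controlled. A controlled scale $\delta$ can be replaced by a smooth one between $\delta$ and $2\delta$, and we do so without mention.

\begin{theorem}[Control down to the resolution]\label{th:scale}
There is a controlled scale with $\delta\le C\tau$ on $Y$.
\end{theorem}

We improve the scale in boundedly many steps. Each step uses concave functions to control smaller balls, and then averages over these balls to produce new concave functions.

In the next two lemmas, $\delta$ is a controlled scale, $p$ ranges over a convex set $\PP$, and $z(p)\in\B$ and $t(p)\ge c\,\delta(z(p))$ are smooth d.c.\ functions. Ratios are smooth and are taken with respect to $t$. A \emph{weight} is a smooth, nonnegative, compactly supported function on $\R^N$.

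\begin{definition}[Admissible functions]
Let $f(y,p)$ be smooth, uniformly bounded and uniformly Lipschitz on $\{|q(y)|\le L\}$, where the uniform constant $L$ is taken as large as the argument requires. We call $f$ \emph{admissible with defect} $\kappa$ if its Hessian on $M\times\PP$ in the direction $(w,\dot p)$ satisfies
\[
\nabla^2f\le\Theta''(\dot p)+Kt|\dot q(w)|^2+\kappa A(w,w)
\]
for a uniform constant $K$.
\end{definition}

Since $|w|^2\le C(t|\dot q(w)|^2+|\dot p|^2)$, the function $h_0$ is admissible with defect $-1$. The function $t\varphi(q-\omega)$ is admissible for smooth $\varphi$ and any vector $\omega$ of ratios. Admissibility persists, with the same defect, when $t$ is replaced by a smaller function $t'$ of the same kind, because $t'/t$ is a ratio. Finally,
\[
\nabla^2(t|q-\omega|^2)\ge t|\dot q(w)|^2-C|q-\omega|A(w,w)-\Theta''(\dot p).
\]
So if $\kappa<0$, then $\tilde f=f-(K+1)t|q-\omega|^2$ satisfies
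\begin{equation}\label{eq:concavify}
\nabla^2\tilde f\le\Theta''-t|\dot q|^2+\tfrac\kappa2A\quad\text{on }\{|q-\omega|\le\rho\},\qquad \rho=\frac{c|\kappa|}{K+1}.
\end{equation}

We differentiate integrals over $M$ as follows. Fix $p$ and $\dot p$, and choose $V$ with $t^{-n}\int e(V)\le\Theta''(\dot p)$. Move the parameter along $p+s\dot p$, and change variables by $x\mapsto\exp_x(sV)$, with Jacobian $J_s$. We may replace $z$, $t$ and $t\omega$ by their first-order expansions in $s$. Our expressions are uniformly Lipschitz in these quantities, so this costs only $\Theta''$. Primes denote derivatives at $s=0$, and
\[
\LL u=u''+2\nu u' .
\]
The operator $\LL$ obeys the chain rule of a second derivative, and $(tu)''=t\LL u$. For $j=J_s(1+\nu s)^{-n}$ we have
\begin{gather*}
q'=\dot q(V),\qquad t\LL q=\nabla^2h(V,V),\qquad(\log j)'=\tr(\nabla V-\nu\id),\\
\LL\log j=-\tr\big((\nabla V-\nu\id)^2\big)-\Ric(V,V).
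\end{gather*}
Every weight satisfies $|d\varphi|^2\le C\varphi$. Hence $m=\varphi(q-\omega)\,j$ satisfies
\begin{equation}\label{eq:weight}
t|\LL m|+t\,m'^2/m\le C\big(e(V)+\Theta''\big).
\end{equation}

\begin{lemma}[Averages are d.c.]\label{lem:averages}
Assume $t\ge\delta(z)$. Let $f$ be admissible and let $\eta>0$.
\begin{enumerate}
\item[(a)] If $|f|\le Ct$, then $t^{-n}\int e^{-f/t}\varphi(q)$ is a ratio for every weight $\varphi$.
\item[(b)] There is a smooth d.c.\ function $\bar d$ with $|\bar d-\dist(z,Y)|\le\eta t$.
\item[(c)] For a vector $\omega$ of ratios, there is a smooth d.c.\ function $\bar f$ with $|\bar f-f(y)|\le C_f(\eta+|q(y)-\omega|)\,t$. Here $C_f$ depends only on $h$ and on the Lipschitz constant of $f$ in $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi$ be positive on $\{|q|\le2\}$, and put $k=f/t$ and $Z=t^{-n}\int e^{-k}\varphi(q)$. We show that $-t\log Z$ is d.c. Since $k$ has bounded oscillation and $\Vol\{|q|\le2\}\ge ct^n$, this function is uniformly Lipschitz, and $e^{-k}\le CZ$. Subtract from $k$ a multiple of $s/(1+\nu s)$, which $\LL$ annihilates, so that $Z'=0$. Then
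\[
(-t\log Z)''=\frac{t^{1-n}}Z\int e^{-k}\big(m\LL k-\LL m+2k'm'-mk'^2\big).
\]
The last two terms sum to at most $m'^2/m$, and admissibility gives $t\LL k\le C(e(V)+\Theta'')$. By \eqref{eq:weight}, the second derivative is at most $\Theta''$.

Statement (a) follows by writing a weight as a difference of two such weights. Next apply the result to $F/\eta'$, where $F$ is admissible and $\eta'$ is small. After multiplication by $\eta'$ we get a d.c.\ function within $C\eta'|\log\eta'|\,t$ of the minimum of $F$ on a large ball. Taking $F=t\sqrt{\eta^2/4+|q|^2}$ gives (b). Taking $F=f+C_ft\sqrt{\eta^2+|q-\omega|^2}$ gives (c).
\end{proof}

The next lemma provides an admissible substitute for the squared distance to a nearby point.

\begin{lemma}[Averaged distance functions]\label{lem:distance}
Let $\mu=t^{-n}\varphi(q-\omega)\,dV$, where $\varphi$ is a weight and $\omega$ is a vector of ratios, and let $|\mu|$ be its mass. For $\eta>0$ there is an admissible function $I$ with defect $0$ and with the following properties in the variable $y$.
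\begin{enumerate}
\item[(i)] We have $\big|I-\int\frac{d(y,x)^2}{2t}d\mu(x)\big|\le\eta t$, $\ |\nabla I|\le\int\frac{d(y,x)}t\,d\mu+\eta$, and $\nabla^2I\le(|\mu|/t+C)g$.
\item[(ii)] Suppose $\mu$ is supported in $B(y,\ell)$. Let $f$ be smooth on $B(y,\ell+t)$, with $|\nabla f|\le L$ and $\nabla^2f\le\lambda g/t$ for some $\lambda\in[0,2]$. Then
\[
\langle\nabla I,\nabla f\rangle(y)\le\eta-\frac1t\int\Big(f(x)-f(y)-\frac{\lambda\,d(y,x)^2}{2t}\Big)d\mu(x).
\]
\end{enumerate}
The admissibility constant $K$ of $I$ depends on $\sup|\omega|$, but not on the d.c.\ bounds of $z$, $t$ and $t\omega$.
\end{lemma}

\begin{proof}
We will choose a large $K_0$, and then $\theta\le1/2$ so that $K_0\theta$ is small. With $z_0=\sum_az_a$, put
\[
S(y,x)=\min_\sigma\Big\{\frac1{2t}\int_0^1|T|^2dr+K_0\int_0^\theta\big(h_0(\sigma)-z_0\big)dr\Big\},\qquad I=\int S\,d\mu(x),
\]
where $\sigma:[0,1]\to M$ runs from $y$ to $x$ with velocity $T$. A minimizer satisfies $\nabla_TT=K_0t\,\mathbf 1_{[0,\theta]}\nabla h_0$. Its total acceleration is therefore $O(K_0\theta t)$, and $|T|$ is within a small multiple of $t$ of $d(y,x)$. The vector $-T(0)/t$ is a supergradient of $S$ in $y$. Varying $\sigma$ by $(1-r)$ times a parallel field gives $\nabla_y^2S\le(1/t+C)g$. This proves (i), and (ii) follows by expanding $f$ along $\sigma$.

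In the same way, for $r\ge\theta$ the minimal action from $y$ in time $r$ has Hessian at most $Cg/\theta t$, and it has $T(r)/t$ as a supergradient at $\sigma(r)$. So the distance between two minimizers from $y$ grows at a bounded exponential rate on $[\theta,1]$, and the map $\sigma(r)\mapsto\sigma(1)$ is uniformly Lipschitz. Consequently
\begin{equation}\label{eq:segment}
\int e(V)(\sigma(r))\,d\mu(x)\le Ct^{-n}\int e(V)\le\Theta''\qquad(r\ge\theta).
\end{equation}

To prove admissibility, let $y$ move along the geodesic with velocity $w$, and let $x$ move with velocity $V$. On $[0,\theta]$ define a field $\xi$ along $\sigma$ by $\xi(0)=w$ and $\nabla_T\xi=\nu T$. Put
\begin{gather*}
\alpha=\int_0^\theta A(\xi,\xi)\,dr,\\
Q=t|\dot q(w)|^2+|\dot z|^2+\dot t^2+e(V)(\sigma(\theta))+\int_\theta^1e(V)(\sigma)\,dr .
\end{gather*}
Below, the constant $C_1$ does not depend on $K_0$ or $\theta$ as long as $K_0\theta\le1$. Integrating $(h_0\circ\sigma)''$ gives $\int_0^1A(T,T)\le C_1t$. On $[0,\theta]$ we have $\frac d{dr}\big(t\dot q(\xi)\big)=\nabla^2h(\xi,T)$, so Cauchy--Schwarz gives $t|\dot q(\xi)|^2\le C_1(Q+\alpha)$. As $dh$ is uniformly injective, the vector $\xi_0=\xi(\theta)-V(\sigma(\theta))$ satisfies $|\xi_0|^2/t\le C_1(Q+\alpha)$. On $[\theta,1]$ set $\xi=V+\frac{1-r}{1-\theta}\xi_0$, with $\xi_0$ transported in parallel. Then $\zeta=\nabla_T\xi-\nu T$ satisfies
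\[
\frac1t\int_0^1|\zeta|^2\le C_1(Q+\alpha).
\]
Let $u(s)$ be the action of the path $\exp_\sigma(s\xi)$, divided by the value of $t$ at $s$. With $q_0=\sum_aq_a$, the variation formulas give
\begin{align*}
u'&=\frac1{t^2}\int_0^1\langle\zeta,T\rangle+K_0\int_0^\theta\dot q_0(\xi),\\
t\LL u&=\frac1t\int_0^1\big(|\zeta|^2-R(\xi,T;\xi,T)\big)+K_0\int_0^\theta\nabla^2h_0(\xi,\xi).
\end{align*}
The curvature bound and $\nabla^2h_0=Cg-A$ yield $t\LL u+tu'^2\le C_1(Q+\alpha)-K_0\alpha$. We now take $K_0=C_1$, so that $\alpha$ drops out.

The varied paths give an upper support function for $I$, with second derivative
\[
t^{1-n}\int\big(m\LL u+2u'm'+u\LL m\big)\le C_1\int Q\,d\mu+Ct^{1-n}\int\big(m'^2/m+|\LL m|\big).
\]
By \eqref{eq:weight} and \eqref{eq:segment}, this is at most $C_1|\mu|\,t|\dot q(w)|^2+\Theta''$. Finally we smooth $I$. Property (ii) survives, because a minimizer from a point near $y$ can be perturbed into a path from $y$ with almost the same initial velocity, endpoint and total acceleration.
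\end{proof}

Now take $p=z$ and $t=\delta(z)$. The following lemma shows that the scale can be lowered to the size of the region on which a given concave function keeps a definite slope.

\begin{lemma}[Lowering the scale]\label{lem:lowering}
There is $\eps_0>0$, depending only on $(n,D,v)$, with the following property. Let $f(y,z)$ be admissible with defect $-1$ for a controlled scale $\delta$, and let $\tilde f$ be as in \eqref{eq:concavify} with $\omega=0$. Then there is a controlled scale $\delta'\le\delta$ such that, whenever $z=h(x)$ and $\delta'(z)\ge2\tau$, the function $\tilde f(\cdot,z)$ is concave on $B(x,3c\delta')$ and
\[
\tilde f(\sigma(s),z)\ge\tilde f(x,z)+\eps_0s\qquad(0\le s\le c\delta')
\]
along some unit speed geodesic $\sigma$ from $x$.
\end{lemma}

\begin{proof}
\emph{Construction of $\delta'$.} Fix $\eps$ so that $|\lambda\cdot\nabla^2h|\le A/4$ for $|\lambda|\le2\sqrt N\eps$. For $j=1,2$ put $F_j=\tilde f-j\eps|h-z|$. By \eqref{eq:concavify}, $F_j-\Theta(z)$ is concave on $\{|q|<\rho\}$, and $\nabla_y^2F_j\le-cg/\delta$. Choose $\rho'$ so that shortest geodesics between points of $\{|q|\le\rho'\}$ stay in $\{|q|<\rho\}$, and put
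\[
m_j(z)=\sup_{|q|<\rho'}F_j .
\]
Choose $\eta\ll\eta_1\ll\rho'^2$, and take $\bar d$ and $\bar f$ from Lemma~\ref{lem:averages}, applied to $\tilde f$ with $\omega=0$. On $G=\{\bar d<4\eta\delta\}$ there is a point $x_0$ with $|q(x_0)|\le5\eta$ and $|F_j(x_0)-\bar f|\le\eta_1\delta/10$.

Suppose $z\in G$ and $m_j\le\bar f+2\eta_1\delta$. Let $|q(y)|\le\rho'$ and $F_j(y)\ge\bar f-\eta_1\delta$. At a small fixed fraction of the geodesic from $x_0$ to $y$ we have $|q|<\rho'$ and $F_j\ge\bar f-\eta_1\delta+c\,d(x_0,y)^2/\delta$. Hence $|q(y)|\le C\sqrt{\eta_1}$. The supremum is thus attained far from the boundary, and joining maximizers by geodesics shows that $m_j$ is almost concave near $z$. Since $m_j$ is lower semicontinuous, $\min\{m_j,\bar f+\eta_1\delta\}$ is almost concave on all of $G$. By Lemma~\ref{lem:extension}, it agrees on $\{\bar d\le2\eta\delta\}$ with a d.c.\ function $m_j^*$. Define
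\[
\delta'=\min\Big\{\delta,\ \tau+\frac{|m_1^*-m_2^*|}\eps+\frac{(\bar d-\eta\delta)_+}\eta+\frac{2(m_1^*-\bar f-\eta_1\delta/2)_+}{\eta_1}\Big\}.
\]
Where $\delta'<\delta$, we have $m_j^*=m_j$ and $m_1-m_2\le\eps\delta'$. A maximizer $y_2$ of $F_2$ then satisfies $\eps|h(y_2)-z|\le m_1-m_2$, so $\dist(z,Y)\le|h(y_2)-z|\le\delta'$.

\emph{The geodesic.} Let $z=h(x)$, so that $m_2\ge\tilde f(x)$ and $\bar d\le\eta\delta$. If $m_1\le\bar f+\eta_1\delta/2$, then $\delta'\le\tau+(m_1-\tilde f(x))/\eps$. Otherwise $m_1-\tilde f(x)\ge\eta_1\delta/4$. In both cases $\delta'\ge2\tau$ gives a point $y$ with
\[
\tilde f(y)-\tilde f(x)\ge\eps|h(y)-h(x)|+c\delta' .
\]
Then $d(x,y)\ge c\delta'$. By concavity the geodesic to $y$ has the required property, with $\eps_0$ equal to $\eps$ times the lower Lipschitz constant of $h$.

\emph{The scale $\delta'$ is controlled.} Fix $L$, and let $c_L$ be small. Scales $t\ge c_L\delta$ are covered by the hypothesis. We now treat $(z,t)$ as independent variables, with $q=(h-z)/t$, on the set where $\delta'<(L+1)t$ and $t<2c_L\delta$. On this set $\delta'<\delta$. Let $m$ be a smoothing of $m_2^*$, and put
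\[
u_\lambda=\frac{\tilde f+\lambda\cdot(h-z)-m}t,\qquad\lambda\in\{\pm2\sqrt N\eps\,e_a\}.
\]
On $\{|h-z|<\rho'\delta\}$ we have $\min_\lambda u_\lambda\le C-\eps|q|$. On $\{|q|\le L\}$ we have $u_\lambda\ge1-L'$ for some uniform $L'$. So, for small $c_L$, the set $U$ where $|h-z|<\rho'\delta$ and all $u_\lambda>-L'$ is convex, contains $\{|q|\le L\}$, and lies in $\{|q|\le C\}$. Put
\[
W=\sum_\lambda\frac1{u_\lambda+L'},\qquad Z=t^{-n}\int_Ue^{-W},\qquad\Xi=t\log Z .
\]
The function $W$ is convex on $U$. We have $c\le Z\le C$, and $\Xi$ is uniformly Lipschitz.

Let $\EE$ and $\Var$ refer to the probability measure proportional to $e^{-W}$. Let $\dot W$ and $\LL_0W$ be computed with the points of $M$ held fixed. Then
\[
\Xi''/t=-\EE\,\LL_0W+\Var(\dot W)-n\nu^2 .
\]
Restrict the measure to a smooth convex sublevel set $\{W\le k\}$; this changes the right side by $o(1)$ as $k\to\infty$. On this set solve $\Delta\phi-dW(\nabla\phi)=\dot W-\EE\dot W$ with Neumann condition, and put $V=\nabla\phi$. Integration by parts and the weighted Reilly formula \cite{KM} give
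\begin{gather*}
\Var(\dot W)=-\EE\,d\dot W(V),\qquad\EE\,dW(V)=\EE\operatorname{div}V,\\
\Var(\dot W)\ge\EE\big[|\nabla V|^2+(\Ric+\nabla^2W)(V,V)\big].
\end{gather*}
When the points move with velocity $V$, we have $\LL W=\LL_0W+2d\dot W(V)+\nabla^2W(V,V)+2\nu\,dW(V)$. Writing $\Var=2\Var-\Var$, we obtain
\[
\Xi''\le-t\,\EE\big[\LL W+|\nabla V-\nu\id|^2+\Ric(V,V)\big]+o(1).
\]
Now $t\LL u_\lambda\le\Theta''-A(V,V)/4$ and $u_\lambda'-u_{-\lambda}'=2\lambda\cdot\dot q(V)$. Hence
\[
t\LL W\ge c\,t|\dot q(V)|^2+cA(V,V)-\Theta''\sum_\lambda(u_\lambda+L')^{-2}.
\]
The last sum has bounded expectation. For small $c_L$, the term $cA$ absorbs the negative part of $t\Ric$. We conclude that $\Xi''\le\Theta''-c\,\mathcal E_L$.

In particular $\Xi$ is almost concave, and $|\Xi|\le Ct$. Apply Lemma~\ref{lem:extension} with $b=(\delta'-Lt)_++(t-c_L\delta)_+$ and with $t/4$ in place of $t$. It shows that $\Xi$ agrees with a d.c.\ function near $\{b=0\}$. So $\mathcal E_L\le\Theta''$ there.
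\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:scale}]
We build controlled scales $\delta_m$ and lists $\mathcal F_m$, of bounded length, of functions admissible for $\delta_m$ with defect $-1$. They will have the following property. For each $x$, either $\delta_m(h(x))\le C\tau$, or some $f\in\mathcal F_m$ satisfies
\[
|\nabla_yf(x,h(x))|^2\le|\nabla h_0(x)|^2-m\eps_0^2/128 .
\]
The second alternative becomes impossible after a bounded number of steps. We start with a constant scale and $\mathcal F_0=\{h_0\}$.

Let $\delta_{m+1}$ be the minimum of the scales given by Lemma~\ref{lem:lowering} for $f\in\mathcal F_m$, and put $t=c\,\delta_{m+1}$ with $c$ as in that lemma. Let $\mathcal F_{m+1}$ consist of the functions $f+\alpha I$. Here $f\in\mathcal F_m$, the coefficient $\alpha$ runs over finitely many powers of $2$, and $I$ comes from Lemma~\ref{lem:distance} for a weight of small support, a small $\eta$, and a constant $\omega$ in a fine finite net.

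Suppose that $\delta_{m+1}(h(x))>C\tau$ and that $f$ has the stated property at $x$. Choose $\omega$ near $q(\sigma(t))$, where $\sigma$ is the geodesic of Lemma~\ref{lem:lowering}. Then $|\mu|\ge c$, and $\tilde f\ge\tilde f(x)+\eps_0t/2$ on the support of $\mu$. The functions $f$ and $\tilde f$ have the same gradient at $x$. Lemma~\ref{lem:distance} therefore gives $|\nabla I|\le2|\mu|$ and $\langle\nabla I,\nabla f\rangle\le-\eps_0|\mu|/4$ at $x$. With $\alpha|\mu|\in[\eps_0/32,\eps_0/16]$, the squared gradient drops by at least $\eps_0^2/128$.
\end{proof}

\begin{corollary}[D.c.\ structure of the image]\label{cor:dc}
\begin{enumerate}
\item[(a)] There is a d.c.\ function $\delta_0\ge\dist(\cdot,Y)$ on $\B$ that vanishes on $Y$.
\item[(b)] Every uniformly bounded, Lipschitz and semiconcave function on $M$ equals $\bar u\circ h$ for a d.c.\ function $\bar u$.
\item[(c)] There is a smooth control with $A\le h^*\Theta''$.
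\end{enumerate}
\end{corollary}

\begin{proof}
For (a), let $\tau\to0$ in Theorem~\ref{th:scale}. For (b), smooth the function, apply Lemma~\ref{lem:averages}(c) with $t=\delta$ and $\omega=0$, and pass to the limit.

For (c), let $w\in T_xM$, and use the bound on $\mathcal E_1$ at $z=h(x)$ and $t=C\tau$, in the direction $(dh(w),0)$. It gives a vector $V$ at a point within $C\tau$ of $x$ such that
\[
A(V,V)+|dh(V)-dh(w)|^2/t\le C\Theta''(dh(w)).
\]
If $\tau$ is small in terms of the smooth manifold $M$, this implies $A(w,w)\le C\Theta''(dh(w))+|w|^2$. The last term is absorbed in $\Theta$.
\end{proof}

\section{D.c.\ parametrizations}\label{sec:param}

We now cover $M$ by boundedly many d.c.\ maps defined on balls of uniform size. Near an almost singular point there is no evident chart of that size. We therefore send a parameter at distance $t$ from the set to be covered to a well-behaved point at distance $O(t)$. These points are selected by configurations that can be deformed from each scale to the next. From now on $\delta$ is the scale of Theorem~\ref{th:scale}.

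\begin{definition}[Frames]
An \emph{$\alpha$-frame at scale $t$} is a tuple $(y_*,x_0,\dots,x_n)$ of points of $M$ such that, for $a\ne b$,
\[
d(x_a,x_b)^2\ge d(y_*,x_a)^2+d(y_*,x_b)^2+\alpha t^2 .
\]
\end{definition}

\begin{lemma}[Existence and deformation of frames]\label{lem:frames}
There are uniform $\alpha_1,\alpha_2,t_0>0$ such that the following holds for $t\le t_0$. Every ball $B(x,t)$ contains a $2\alpha_1$-frame. Any two $\alpha_1$-frames in $B(x,2t)$ are joined, after permuting the $x_a$ in one of them, by a path of $\alpha_2$-frames in $B(x,10t)$ of length at most $Ct$.
\end{lemma}

\begin{proof}
By compactness it suffices to consider a limit of the spaces $(t^{-1}M,x)$ with $t\to0$. This is an $n$-dimensional Alexandrov space of nonnegative curvature. Frames and paths of frames in it lift to the sequence, since the condition is open.

Regular points are dense, and near each of them there are charts with bi-Lipschitz constant as close to $1$ as we like \cite{BGP}. This gives existence. Given two frames, move their centers to regular points and slide the $x_a$ toward the centers. By Toponogov's theorem the comparison angles stay obtuse. A geodesic between regular points consists of regular points \cite{PetPar}, so we can cover it by finitely many such charts and move a small frame along it. It remains to note that Euclidean frames form a connected set up to orientation.
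\end{proof}

\begin{proposition}[Approximate retractions]\label{prop:retraction}
There are boundedly many balls $B$ of uniform radius and smooth d.c.\ maps $\Pi:2B\to Y$ such that every $z\in Y$ satisfies $z\in B$ and $|\Pi(z)-z|\le C\tau$ for one of them.
\end{proposition}

\begin{proof}
\emph{From frames to points.} There is a uniform $\eta_0>0$ with the following property. Let $z(p)$ and $t(p)$ be smooth and d.c., with $\delta(z)\le t\le t_0$, and let $\omega_*,\omega_0,\dots,\omega_n$ be vectors of ratios. Suppose that, for each $p$, these are within $\eta_0$ of the $q$-coordinates of an $\alpha_2/2$-frame contained in $\{|q|\le C\}$. Then there is a smooth map $y(p)$ such that $h\circ y$ is d.c.\ and $|h(y)-z|\le Ct$.

To see this, take $I_a$ from Lemma~\ref{lem:distance}, with a weight of small support centered at $\omega_a$ and with $\eta$ small. By (i), $I_b/|\mu_b|$ is close to $d(\cdot,x_b)^2/2t$ and has Hessian at most $(1+Ct)g/t$. Insert it in (ii) for $I_a$. After decreasing $t_0$, the frame inequality gives $\langle\nabla I_a,\nabla I_b\rangle\le-c$ for $a\ne b$, wherever $|q-\omega_*|$ is small.

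Add $\kappa h_0$ for a small $\kappa>0$, and apply \eqref{eq:concavify} with $\omega=\omega_*$. We obtain functions $f_a$ that satisfy $\nabla^2f_a\le\Theta''-\kappa A/2$ and $\langle\nabla f_a,\nabla f_b\rangle\le-c$ on $\{|q-\omega_*|\le\rho\}$. The constants $c,\kappa,\rho$ do not depend on the d.c.\ bounds of the data, so we may take $\eta_0\ll\rho$.

Any $n$ of these $n+1$ gradients are linearly independent, and $\min_adf_a(w)\le-c|w|$ for all $w$. By Lemma~\ref{lem:averages}(c), there are d.c.\ functions $\bar f_a$ within $C\eta_0t$ of $f_a(y_*)$. By concavity, $F=\min_a(f_a-\bar f_a)$ attains its maximum over a ball of radius $c\rho t$ at a point $y(p)$ within $C\eta_0t$ of $y_*$. All $n+1$ entries are equal at this point. So $y(p)$ is smooth in $p$, and $F\le F(y(p))-c\,d(\cdot,y(p))$.

For small $\eps$, the function $F+\eps h_k$ has the same maximizer. Both $\max F$ and $\max(F+\eps h_k)$ are almost concave in $p$. Their difference is $\eps h_k(y(p))$, which is therefore d.c.

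\emph{Recognizing the shape of a ball.} Let $p=(z,s)\in\B\times[0,t_0/2]$ and $t=\delta(z)+s$. Fix $\eta\ll\eta_0$ and a weight $\varphi$ of radius $\eta$. Let $\mathbf s(p)$ be the vector with entries
\[
|\mu_\omega|=t^{-n}\int\varphi(q-\omega)\qquad\text{and}\qquad t^{-n}\int e^{-I_\omega/t}\varphi(q-\omega'),
\]
where $\omega,\omega'$ run over a fine net of a large ball, and $I_\omega$ is taken with high accuracy. These entries are ratios by Lemma~\ref{lem:averages}(a). If $q(x_1)$ and $q(x_2)$ are near $\omega$ and $\omega'$, then both masses are at least $c\eta^n$, and the second entry is
\[
|\mu_{\omega'}|\exp\Big(-|\mu_\omega|\Big(\frac{d(x_1,x_2)^2}{2t^2}+O(\eta)\Big)\Big).
\]
So there is $\eta'>0$ with the following property. If $|\mathbf s(p)-\mathbf s(p')|\le\eta'$ in the maximum norm, then each configuration in the ball of $p$ has a copy in the ball of $p'$, with the same $q$-coordinates and rescaled squared distances up to $O(\eta)$.

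\emph{A monotone parameter.} Choose $\Theta$ so that each $\Theta\pm t\mathbf s_k$ is convex, and put
\[
\lambda(z,s)=\frac{\Theta(z,s)-\Theta(z,0)-C\delta(z)}t .
\]
This is a ratio. For large $C$, convexity shows that each $\lambda\pm\mathbf s_k$ is nondecreasing in $s$. Hence $\mathbf s(z,s)=Q_z(\lambda(z,s))$ for a $1$-Lipschitz function $Q_z$, which we extend by constants outside the range of $\lambda(z,\cdot)$. Divide $Y$ into boundedly many classes, in each of which the $Q_z$ are within $\eta'/10$ of one of them, say $Q=Q_{z^*}$.

Fix a class, and subdivide the bounded interval of values of $\lambda$ with step $\eta'/4$. At each node, $Q$ is the vector $\mathbf s$ of a ball centered at $z^*$, in which we choose a $2\alpha_1$-frame. Copy each frame into the ball of the preceding node, and join it to the frame there by Lemma~\ref{lem:frames}, relabelling as we go. Smoothing the resulting $q$-coordinates gives a path $\Omega(\lambda)$ with uniform $C^2$ bounds. Whenever
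\begin{equation}\label{eq:certificate}
|\mathbf s(p)-Q(\lambda(p))|\le\eta'/2,
\end{equation}
the ball of $p$ contains an $\alpha_2/2$-frame whose coordinates are within $\eta_0$ of $\Omega(\lambda(p))$.

\emph{Choosing the scale.} Let $\tilde Q$ be a smoothing of $Q$ within $\eta'/10$. Apply Lemma~\ref{lem:threshold} with $\eps=\eta'/5$ to the d.c.\ function $t|\mathbf s-\tilde Q(\lambda)|-\eps\delta$. We get a d.c.\ function $\sigma(z)$ that vanishes on the class, such that \eqref{eq:certificate} holds for $s\ge\sigma(z)$. Let $s(z)$ be smooth and d.c., between $\sigma$ and $\sigma+\tau$.

Both $s$ and $\delta$ are uniformly Lipschitz and are $O(\tau)$ on the class. So the class is covered by boundedly many balls $B$ of uniform radius such that $\delta+s\le t_0/2$ on $2B$. On $2B$, apply the first step with $t=\delta(z)+s(z)$ and the ratios $\Omega(\lambda(z,s(z)))$, and put $\Pi=h\circ y$.
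\end{proof}

\begin{theorem}[D.c.\ parametrizations]\label{th:param}
There are boundedly many maps $r:4B\to M$, where $B\subset\R^n$ is a ball of uniform radius, with the following properties. Each $r$ is a uniform limit of smooth maps $r_\tau$ such that $h\circ r_\tau$ is d.c. Each $r$ comes with a coordinate projection $\pi:\R^N\to\R^n$, and the images of the sets $E=\{u\in B:\pi h(r(u))=u\}$ cover $M$.
\end{theorem}

\begin{proof}
Write $\delta_0=\Theta_1-\Theta_2$ as in Corollary~\ref{cor:dc}(a), and let $z\in Y$. For $\lambda\in\partial\Theta_2(z)$ we have
\[
\Theta_1(z')\ge\Theta_1(z)+\lambda\cdot(z'-z)+\dist(z',Y).
\]
So $\partial\Theta_1(z)$ contains a translate of the unit ball of the normal space of $Y$ at $z$. Choose a coordinate splitting $z=(u,v)\in\R^n\times\R^{N-n}$ in which this ball projects onto a set containing a ball of radius $c$ in $\R^{N-n}$. The projection of $\partial\Theta_1(z)$ then contains $\lambda_0$ and every $\lambda_0+\eps e_k$, for a uniform $\eps$ and some $\lambda_0$ in a finite grid.

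The function $\Theta^*(u,\lambda)=\max_v(\lambda\cdot v-\Theta_1(u,v))$, with $v$ in a large cube, is concave in $u$. At our point,
\[
v_k=\frac{\Theta^*(u,\lambda_0+\eps e_k)-\Theta^*(u,\lambda_0)}\eps .
\]
Thus there are boundedly many d.c.\ maps $\iota:\R^n\to\R^N$ such that each $z\in Y$ equals $\iota(\pi z)$ for one of them.

Along a sequence $\tau\to0$, the maps $\Pi$ of Proposition~\ref{prop:retraction} converge, and each point of $Y$ is fixed by one of the limits. Take $r_\tau=h^{-1}\circ\Pi\circ\iota_\tau$, where $\iota_\tau$ is a mollification of $\iota$. Restrict these maps to balls of uniform radius in their domains.
\end{proof}

\section{The mass bound}\label{sec:mass}

The following estimate is stronger than the first part of the Main Result, and we will need its full strength.

\begin{theorem}[Bound on curvature integrals]\label{th:mass}
Let $\Theta_0$ be a smooth convex $1$-Lipschitz function on $\B$, and let $0\le2j\le n$. Put
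\[
F=\sup\big\{|[R^jB_1\cdots B_{n-2j}]|\ :\ |B_l|\le A+h^*\Theta_0''\big\}.
\]
Then $\int_MF\,dV\le C(n,D,v)$.
\end{theorem}

\begin{proof}
Since $R=(R+g^2/2)-g^2/2$ and $g\le A$, we may replace $R$ by $R+g^2/2$ in the definition of $F$. Let $r:4B\to M$ be one of the smooth maps $r_\tau$. For a control $\Theta$, the composite $\Theta\circ h\circ r$ is d.c. The chain rule and Corollary~\ref{cor:dc}(c) therefore give a control on $4B$ with $r^*(A+h^*\Theta_0'')\le\Theta''$. We also have
\[
dh(\nabla dr)=(h\circ r)''-r^*\nabla^2h .
\]
So, after enlarging $\Theta$, the components $\Gamma^\alpha$ of $\nabla dr$ in an orthonormal basis satisfy $|\Gamma^\alpha|\le\Theta''$.

Put $\gamma=r^*g$ and $\mathcal R=r^*(R+g^2/2)$. The Gauss equation for $r$ reads
\[
-\frac12\sum_{a,b}(du^a\otimes du^b)\,\partial_a\partial_b\gamma=r^*R+\frac12\sum_\alpha\Gamma^\alpha\Gamma^\alpha .
\]
Let $\Psi$ be smooth, convex and uniformly bounded on $4B$, and let $\phi$ be a cutoff equal to $1$ on $B$ and supported in $2B$. Multiply the Gauss equation by $\phi\,(\Psi'')^{n-2}$ and integrate by parts twice. The left side becomes $-\frac12\int[\phi''\gamma(\Psi'')^{n-2}]$. Since $[\mathcal R(\Psi'')^{n-2}]\ge0$, we get
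\begin{equation}\label{eq:linear}
\int_B\Big([\mathcal R(\Psi'')^{n-2}]+[\Theta''(\Psi'')^{n-1}]\Big)\le C\int_{2B}\det(\Psi''+\Theta''+\id)\le C .
\end{equation}
The last inequality holds because the integral is the volume of the image of a uniformly bounded gradient map.

Let $G=F(r)(\Jac r)^2$ and $m=1+\int_BG$. Choose a smooth positive function $f$ on the closure of $4B$ with $f\ge G$ on $B$ and $\int f\le m$. By \cite{CNS}, the Dirichlet problem $\det\Psi''=f/m$, $\Psi|_{\partial(4B)}=0$, has a smooth convex solution. It is uniformly bounded by Alexandrov's estimate. Let $H$ be the integrand on the left of \eqref{eq:linear}. Lemma~\ref{lem:pointwise} with $S=\Psi''$ gives
\[
G\le C(G/m)^{1+j-n}H^{n-j},\qquad\text{that is,}\qquad G\le Cm^{1-1/(n-j)}H\quad\text{on }B .
\]
Integrating yields $m-1\le Cm^{1-1/(n-j)}$, so $m\le C$.

Along a subsequence, the differentials of the d.c.\ maps $h\circ r_\tau$ converge almost everywhere. By Fatou's lemma, the bound $\int_BF(r)(\Jac r)^2\le C$ holds for the limit maps. Almost everywhere on $E$ we have $d(\pi h)\circ dr=\id$, so $\Jac r\ge c$. The area formula now gives $\int_{r(E)}F\le C$, and these sets cover $M$.
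\end{proof}

The form $R^k$ satisfies the first Bianchi identity, so its norm is bounded by its values on pairs of equal $2k$-planes \cite{Thorpe}. These values are of the form $[R^kB_1\cdots B_{n-2k}]$ with $B_l$ of rank one and $|B_l|\le g$. This proves the first part of the Main Result.

\section{Continuity of curvature measures}\label{sec:conv}

Let $M_i\in\mathcal M(n,D,v)$ converge to $X$. Lifting one net of $X$ to the $M_i$ gives embeddings $h_i$, as in Proposition~\ref{prop:embedding}, that converge uniformly to a bi-Lipschitz embedding $h$ of $X$. Put $Y=h(X)$. The metrics $g_i$ cannot in general be approximated uniformly by tensors pulled back from $\R^N$. The next lemma shows that they can be approximated in the sense required by Theorem~\ref{th:mass}.

\begin{lemma}[Approximation of the metric]\label{lem:approx}
For every $\eps>0$ there are a smooth symmetric tensor $\beta$ on $\R^N$ and a smooth convex $1$-Lipschitz function $\Theta$ such that, for large $i$,
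\[
|g_i-h_i^*\beta|\le\eps\,(g_i+h_i^*\Theta'').
\]
\end{lemma}

\begin{proof}
Pass to the limit in Corollary~\ref{cor:dc}. We get a d.c.\ function $\delta_0\ge\dist(\cdot,Y)$ that vanishes on $Y$. For each $o$ in a countable dense subset of $X$, we also get a d.c.\ function whose composite with $h$ is $d(o,\cdot)^2$. Let $\Theta_0$ be a $1$-Lipschitz convex function on $\R^N$ that is a sum of positive multiples of the convex parts of all these functions. For $z=h(x)$, define the linear subspace
\[
T_z=\{\omega:\ \Theta_0(z+s\omega)+\Theta_0(z-s\omega)-2\Theta_0(z)=o(s)\}.
\]
We claim that there is a quadratic form $\beta_z$ with the following property: if $x_i\to x$, $w_i\in T_{x_i}M_i$ and $dh_i(w_i)\to\omega\in T_z$, then $|w_i|^2\to\beta_z(\omega)$.

Let $\omega\in T_z$. Since $\delta_0(z\pm s\omega)=o(s)$, there are points $y^\pm(s)\in X$ with $h(y^\pm)=z\pm s\omega+o(s)$. Along a sequence $s\to0$, they converge after rescaling to vectors $\eta^\pm$ of the tangent cone at $x$. For each $o$, the derivatives of $d(o,\cdot)^2$ along $\eta^+$ and $\eta^-$ sum to zero. Let $o$ approach an interior point of a shortest geodesic from $x$ with direction $\xi$. The first variation formula gives $\langle\xi,\eta^+\rangle+\langle\xi,\eta^-\rangle=0$. Such directions are dense, so $\eta^+$ and $\eta^-$ are opposite and have equal length.

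Lift $y^\pm$ to $M_i$ and put $v_i^\pm=s^{-1}\log_{x_i}y_i^\pm$. Write $o(1)$ for errors that vanish when first $i\to\infty$ and then $s\to0$. Toponogov's theorem gives $v_i^++v_i^-=o(1)$. Semiconcavity gives $dh_i(v_i^\pm)\ge\pm\omega-o(1)$ in each coordinate. Hence $dh_i(v_i^+)=\omega+o(1)$, and so $w_i=v_i^++o(1)$ and $|w_i|\to|\eta^+|$. Thus $\omega\mapsto|\eta^+|^2$ is a limit of quadratic forms on $T_z$. Any quadratic extension $\beta_z$ to $\R^N$ satisfies the claim.

Let $\Theta_s$ be the mollification of $\Theta_0$ at scale $s$. As $s\to0$, $s\,\Theta_s''(z)$ converges to the Hessian at $0$ of the mollified directional derivative of $\Theta_0$ at $z$. This is a nonnegative form whose kernel is $T_z$. Hence the convex $1$-Lipschitz functions
\[
\Theta^J=\sum_{j=1}^J2^{-j}\,\Theta_{4^{-j}}
\]
satisfy $(\Theta^J)''(z)(\omega,\omega)\to\infty$ as $J\to\infty$, uniformly for $\omega$ in compact sets disjoint from $T_z$.

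By the claim, there is $\eps'>0$ such that, for large $i$, every unit vector $w$ at a point near $x$ with $\dist(dh_i(w),T_z)\le\eps'$ satisfies $|1-\beta_z(dh_i(w))|\le\eps$. For the other unit vectors, $\eps(\Theta^J)''$ exceeds this error once $J$ is large and the neighborhood is small. Cover $Y$ by finitely many such neighborhoods, take the largest $J$, and glue the $\beta_z$ with a partition of unity.
\end{proof}

We can now prove the second part of the Main Result.

\begin{theorem}[Continuity of curvature measures]
The measures $\Lambda_{n-2k}(M_i,\cdot)$ converge weakly to a measure that depends only on $X$.
\end{theorem}

\begin{proof}
The total variations are bounded by Theorem~\ref{th:mass}, and the functions $\phi\circ h$ with $\phi\in C^\infty(\R^N)$ are dense in $C(X)$. So it suffices to prove that $\Phi_i(g_i)$ converges, where
\[
\Phi_i(\gamma)=\int_{M_i}(\phi\circ h_i)\,[R_\gamma^k\gamma^{n-2k}]_\gamma\,dV_\gamma .
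\]
The limit is then independent of the sequence, because two sequences can be interlaced.

Let $\mathcal B$ be the space of sequences $tg_i+h_i^*\beta$, where $t\in\R$ and $\beta$ is a smooth symmetric tensor on $\R^N$. The identity $2a\,dx\,dy=d(ax)\,dy+d(ay)\,dx-da\,d(xy)$ shows that every $\beta$ has the form $\sum s_{ab}\,du_a\,du_b$ with constant $s_{ab}$. Moreover $|\nabla^2(u_a\circ h_i)|\le CA_i$.

Fix a finite-dimensional subspace of $\mathcal B$ and a uniformly positive definite element of it. By Lemma~\ref{lem:metric} and Theorem~\ref{th:mass}, the $\Phi_i$ extend to holomorphic functions on a fixed complex neighborhood of this element, with bounds independent of $i$. By \eqref{eq:variation}, on the same neighborhood,
\begin{equation}\label{eq:small}
|D\Phi_i(\gamma)\,B|\le C\eps\qquad\text{whenever }|B|\le\eps\,(g_i+h_i^*\Theta''),
\end{equation}
with $C$ independent of $i$, of $\eps$, and of the $1$-Lipschitz convex function $\Theta$.

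Let $\gamma_0\in\mathcal B$ be the pullback of the Euclidean metric. We claim that $D^m\Phi_i(\gamma_0)(B_1,\dots,B_m)$ converges for all $m\ge0$ and all $B_l\in\mathcal B$. By multilinearity we may assume that each $B_l$ is either $g_i$ or a pullback. We argue by induction on the number of arguments equal to $g_i$.

Suppose there are none. Choose functions $u=(u_a)$ that include the coordinates of $\R^N$ and express all the $B_l$. For positive definite $s$, the metric $\sum s_{ab}\,h_i^*(du_a\,du_b)$ is induced by the embedding $s^{1/2}u\circ h_i$. The second fundamental forms of this embedding are bounded by $CA_i$, so its normal cycles have bounded mass by Theorem~\ref{th:mass}. By Perelman's stability theorem \cite{Kap}, there are homeomorphisms $M_i\to X$ arbitrarily close to the Gromov--Hausdorff approximations. Theorem~\ref{th:CSC} therefore applies, and $\Phi_i$ converges at this metric. Such matrices $s$ fill a real open set whose closure contains the matrix of $\gamma_0$. By Vitali's theorem, $\Phi_i$ converges near that matrix together with all its derivatives.

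Now suppose $B_1=g_i$, and let $\beta$ be given by Lemma~\ref{lem:approx}. By \eqref{eq:small} and Cauchy's estimates in the directions $B_2,\dots,B_m$,
\[
\big|D^m\Phi_i(\gamma_0)(g_i-h_i^*\beta,B_2,\dots,B_m)\big|\le C\eps
\]
for large $i$, with $C$ independent of $\eps$. The term with $h_i^*\beta$ in place of $g_i$ converges by induction. Since $\eps$ is arbitrary, the claim follows.

Finally, the functions $t\mapsto\Phi_i((1-t)\gamma_0+tg_i)$ are holomorphic and uniformly bounded on a fixed neighborhood of $[0,1]$. All their Taylor coefficients at $0$ converge. By Vitali's theorem they converge at $t=1$.
\end{proof}

\end{document}
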